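\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\lm}{\lambda_{max}}
\newcommand{\be}{\bar\eta}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\dist}{dist}

\title{On the universality of the real Ginibre edge law for parity preserving particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a translation invariant, finite range particle system $\eta_t$ on $\Z$ which conserves the number of particles modulo two and creates nothing out of the vacuum. Particles may jump, annihilate and branch at arbitrary local rates. We prove that, under a mild accessibility condition, two upper bounds determine its scaling limit. If the particles spread at most diffusively and their time-averaged density is $O(t^{-1/2})$, then the rescaled occupied set converges to the process of real eigenvalues of the real Ginibre ensemble. In particular, for the step initial condition there are $v\in\R$ and $D>0$ such that
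\[
\lim_{t\to\infty}\pr\big[\max\eta_t<vt+x\sqrt{2Dt}\,\big]=\pr[\lm<x],
\]
where $\lm$ has the limiting law of the shifted largest real eigenvalue. No integrability, duality, monotonicity or small parameter is assumed.

We verify the two bounds for all small perturbations of annihilating dynamics, and for a family of systems with arbitrarily strong branching. The Ginibre edge law therefore holds on an open set of transition rates.
\end{abstract}

\section{Introduction and the main results}\label{sec1}

A limit law from random matrix theory earns the name universal once it is known to govern large families of systems that have no exact solution. This paper proves such a statement for the largest real eigenvalue $\sqrt N+\lm$ of an $N\times N$ matrix with independent $N(0,1)$ entries. The $N\to\infty$ law of $\lm$ was studied by Rider and Sinclair \cite{RS}. Poplavskyi, Tribe and Zaboronski \cite{PTZ} found its tails,
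\begin{equation}\label{tails}
\pr[\lm<x]=\begin{cases}1-\frac14\erfc(x)+O(e^{-2x^2}),&x>0,\\[2pt]
\exp\Big(\frac{\zeta(3/2)}{2\sqrt{2\pi}}\,x+O(1)\Big),&x<0,\end{cases}
\end{equation}
see \cite{BB,FTZ} for refinements. They also proposed that this law defines a universality class extending beyond matrices.

The basis for the proposal is a coincidence with annihilating Brownian motions (ABM's), which is also our starting point. For measurable $s:\R\to[-1,1]$, let $\K=\K^s_u(x,y)$ be the bounded solution of $\partial_u\K=\frac12\Delta\K$ on $\{x<y\}$ which equals $1$ on the diagonal and $s(x)s(y)$ at $u=0$. For a finite set $Z$ put $s_Z(x)=(-1)^{|Z\cap(x,\infty)|}$.

\begin{thm}[\cite{TZ,GPTZ,TZ2}]\label{known}
Standard ABM's started from a finite set $Z$ form, at time $u>0$, a Pfaffian point process with kernel
\[
\frac12\begin{pmatrix}\K&-\partial_y\K\\-\partial_x\K&\partial_x\partial_y\K\end{pmatrix}\quad(x<y),\qquad \K=\K^{s_Z}_u .
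\]
For $u=\frac12$, the same kernel with $s=0$, respectively $s=\one_{(0,\infty)}$, describes the bulk, respectively the edge, scaling limit of the real eigenvalues of the real Ginibre ensemble.
\end{thm}

Proofs of convergence to these processes have relied on exact structure: Pfaffian formulae for nearest neighbour walks \cite{GPTZ}, or a representation by coalescing random walks \cite{NRS,BMSV}. The renormalisation group analysis of Cardy and T\"auber \cite{CT} predicts much more. What should matter is the conservation of parity, and reactions such as $A\to3A$ should be irrelevant below a critical rate. Systems with such reactions are not monotone and in general have no dual. The work of Bramson and Gray \cite{BG} concerns a single offspring, which breaks parity. Special models with double branching are treated in \cite{Sud,SS2}, and the difficulties of the general case are discussed in \cite{SS,Sw}.

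We consider the following systems. A configuration is a set $\eta\subset\Z$. Fix a range $\rho\ge1$ and rates $\alpha(\xi,E)\geq0$, indexed by sets $\xi,E\subset\Z\cap[-\rho,\rho]$ with $0\in\xi$ and $|E|$ even. The generator is
\begin{equation}\label{gen}
\G F(\eta)=\sum_{x\in\eta}\sum_E\alpha\big((\eta-x)\cap[-\rho,\rho],E\big)\big[F(\eta\,\triangle\,(x+E))-F(\eta)\big].
\end{equation}
This is the general form of a translation invariant, finite range, parity preserving dynamics in which every transition occurs near a particle. Given a velocity $v$, write $\be_t=\eta_t-vt$, and let $h_t$ be the largest distance from a point of $\be_t$ to the interval $[\min\eta_0,\max\eta_0]$. Our hypotheses are that for some $v$ and $C_0$, all finite $\eta_0$ and all $T\ge1$:
\begin{itemize}
\item[(H0)] $\eta_0$ can reach a configuration with at most one particle, and $\{0\}$ can reach $\{x\}$ for some $x\ne0$;
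\item[(H1)] $\E\sup_{t\le T}h_t\le C_0\sqrt T$;
\item[(H2)] $\E\int_0^T|\be_t\cap I|\,dt\le C_0T$ for every interval $I$ of length $\sqrt T$.
\end{itemize}
Thus (H1) says that the spreading is at most diffusive, and (H2) that the density is at most of order $t^{-1/2}$ on time average. Our main result is that these two exponents leave no freedom in the limit.

\begin{thm}\label{main}
Assume (H0)--(H2). There is $D>0$ with the following property. Let $\theta\in(0,1]$, and let $\eta_0$ contain each site of $\Z$, respectively of $\Z\cap(-\infty,0]$, independently with probability $\theta$. Then for every finite union $J$ of bounded intervals,
\[
\pr\big[(2Dt)^{-1/2}\be_t\cap J=\emptyset\big]
\]
converges as $t\to\infty$ to the probability that the bulk, respectively the edge, Ginibre process of Theorem \ref{known} has no point in $J$. In the second case, for all $x\in\R$,
\begin{equation}\label{edge}
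\lim_{t\to\infty}\pr\big[\max\eta_t<vt+x\sqrt{2Dt}\,\big]=\pr[\lm<x].
\end{equation}
\end{thm}

\noindent{\bf Remark.} The theorem is about the occupied set rather than the counting measure. When there is branching, a point of the limit represents a microscopic cloud of an odd number of particles.

\medskip
Next we give two classes of systems which satisfy the hypotheses. Call rates $\alpha_0$ \emph{annihilating} if there are $\rho_0\le\rho$ and a symmetric probability $\mu$ on $\{\pm1,\dots,\pm\rho_0\}$ such that:
\begin{itemize}
\item[(B1)] no transition increases the number of particles;
\item[(B2)] a particle with no other particle within distance $\rho_0$ only jumps, by $z$ at rate $\mu(z)$;
\item[(B3)] every other particle has a transition of positive rate which decreases the number of particles.
\end{itemize}

\begin{thm}\label{weak}
Let $\alpha_0$ be annihilating. There is $\varepsilon=\varepsilon(\alpha_0,\rho)>0$ such that (H0)--(H2) hold for $\alpha=\alpha_0+\alpha_1$ whenever $\alpha_1\ge0$ and $\sum_E\alpha_1(\xi,E)\le\varepsilon$ for all $\xi$.
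\end{thm}

No symmetry or algebraic structure is required of $\alpha_1$. After a change of time unit, the theorem covers a full neighbourhood of $\alpha_0$ in the cone of rates. The second class has no small parameter. Introduce the spins $\sigma_x=(-1)^{|\eta\cap(x,\infty)|}$.

\begin{thm}\label{strong}
Suppose that $\alpha(\xi,\{0,\pm1\})>0$ for all $\xi$, and that $\G\sigma_x=\sum_z\mu(z)(\sigma_{x+z}-\sigma_x)$ on finite configurations for some finitely supported $\mu\ge0$. Then (H0)--(H2) hold.
\end{thm}

Here each spin flips at the rate of a voter model, but the flips of nearby spins may be synchronised in a configuration dependent way. Some concrete cases follow.

\begin{cor}
The limit \eqref{edge}, with the tails \eqref{tails}, holds for:
\begin{itemize}
\item[(i)] annihilating random walks with symmetric steps charging all of $\{\pm1,\dots,\pm\rho_0\}$ and with any local branching into an even number of offspring at a small rate, for instance the interfaces of the rebellious voter model \cite{SS} at weak selection;
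\item[(ii)] the symmetric simple exclusion process in which neighbouring particles annihilate at any fixed positive rate;
\item[(iii)] the double branching annihilating random walk of \cite{Sud,SS}, for any positive jump rate and any branching rate.
\end{itemize}
\end{cor}

Items (i) and (ii) follow from Theorem \ref{weak}, and (iii) from Theorem \ref{strong}. The pure exclusion process, which is compared with $\lm$ in \cite{PTZ}, violates (H0) and (H2), and we say nothing about it. We also do not decide whether (H1) and (H2) persist up to the critical branching rate in (i). By Theorem \ref{main}, these two bounds are all that remains to be proved there.

The intuition for Theorem \ref{main} is as follows. By (H1) and (H2), the progeny of one particle is typically of bounded size. This forces it to return to a single particle with finite mean return time, and then (H1) gives its displacement a finite variance. The progeny thus moves like one Brownian particle. Finite variance is also exactly what two such objects need in order to meet at microscopic distance, where they can annihilate. For Theorem \ref{weak}, three annihilating walks spread to distance $r$ with probability of order $r^{-3}$, while a particle has of order $r^2$ opportunities to branch on that scale. This is the heuristic of \cite{CT}. We show by induction on the scale that some exponent larger than $2$ survives the perturbation.

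Several ingredients come from earlier work. The description of initial conditions for ABM's by weak limits of spin profiles is that of \cite{HOV,TZ2}. The function $f$ in Section \ref{sec3} is the number of inversions used in \cite{CD,BFMP,SS2}. The singular test function in Section \ref{sec4} follows an idea of Iscoe \cite{Is}. The correctors and the good-$\lambda$ inequality are standard devices of homogenisation and martingale theory.

Theorems \ref{main}, \ref{weak} and \ref{strong} are proved in Sections \ref{sec2}, \ref{sec3} and \ref{sec4}, which are independent of each other. The proofs of three technical lemmas are deferred to Appendix \ref{app}.

\section{The proof of Theorem \ref{main}}\label{sec2}

All processes are built from one family of Poisson clocks, indexed by $(x,\xi,E)$. A ring is ignored unless $(\eta-x)\cap[-\rho,\rho]=\xi$. Two parts of a configuration use different clocks, and evolve as independent copies of the process, until they come within distance $2\rho$. Processes with infinitely many particles are local limits of finite ones. Positions are measured in the frame moving with velocity $v$, and $r(\eta)$ denotes the diameter of $\eta$. In this section the constants $c,C>0$ may depend on the system.

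Apply (H1), Markov's inequality and the strong Markov property each time the hull has grown by a further $2C_0\sqrt T$. Since overshoots are at most $\rho$, this gives
\begin{equation}\label{front}
\pr\Big[\sup_{t\le T}h_t>a\sqrt T\Big]\le Ce^{-ca},\qquad T\ge1.
\end{equation}
Applying \eqref{front} to the two sides of an empty interval of length $b>6\rho$, we get
\begin{equation}\label{corridor}
\pr[\text{its middle third is not empty at some time }t\le T]\le Ce^{-cb/\sqrt T}.
\end{equation}
Finally, let $r(\eta_0)\le\sqrt T$ and let $U$ be an independent uniform time in $[0,T]$. By \eqref{front} and (H2),
\begin{equation}\label{tight}
\pr[|\eta_U|>N]\le Ce^{-ca}+Ca/N\qquad\text{for all }a,N\ge1.
\end{equation}

\subsection{The progeny of a single particle}

The next two lemmas are proved in the Appendix.

\begin{lemma}\label{stable}
If $\eta_0=\{0\}$, then $\lim_{t\to\infty}\pr[|\eta_t|=1]$ exists and is positive.
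\end{lemma}

\begin{lemma}\label{regen}
Run $n$ independent copies of the process, each from one particle. Let $\nu$ be the first positive integer time at which every copy consists of one particle. Let $R$ be the largest distance, up to time $\nu$, of any particle from the starting point of its copy. Then $\E\nu<\infty$ and $\E R^2<\infty$.
\end{lemma}

Successive cycles of this kind are independent and identically distributed. The displacement of a copy over a cycle has finite variance. Its mean is zero, by \eqref{front} and the law of large numbers. It is not constant: by (H0), with positive probability $\nu=1$ and this copy alone has moved, and with positive probability $\nu=1$ and nothing has moved.

For $n=1$, let $D>0$ be this variance divided by $\E\nu$. The maximum of $R$ over $O(L^2)$ cycles is $o(L)$ in probability. So Donsker's theorem gives, for $\eta_0=\{0\}$,
\begin{equation}\label{donsker}
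L^{-1}\be_{L^2t}\Longrightarrow\{B_t\}\qquad(L\to\infty),
\end{equation}
uniformly on compact time intervals in the Hausdorff metric, where $B$ is a Brownian motion of variance $D$ per unit time.

\subsection{Finite systems}

Let $\tau=\inf\{t:|\eta_t|\le1\}$.

\begin{lemma}\label{collapse}
$\displaystyle\lim_{A\to\infty}\ \sup_{r\ge1}\ \sup_{r(\eta_0)\le r}\pr[\tau>Ar^2]=0$.
\end{lemma}

\begin{proof}
First let $|\eta_0|=n\ge2$, and allow constants to depend on $n$. We claim that with probability at least $c$ the number of particles drops below $n$ before time $Cr^2$.

Start independent copies from the $n$ particles and observe them at the ends of the cycles of Lemma \ref{regen}. The gaps $G^i_k$ between consecutive copies are centred random walks in $k$, of finite positive variance. Let $k_*$ be the first $k\geq0$ with $\min_iG^i_k\le d$, where $d$ is a large constant. From any point of $[b,2b]$, $b\ge1$, such a walk becomes negative within $Cb^2$ steps with probability at least $c$. So the expected number of $k<k_*$ with $G^i_k\in[b,2b]$ is at most $Cb^2$.

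Two copies can come within distance $2\rho$ during a cycle only if $2R+2\rho$ is at least the smallest gap at its start. Hence the probability that this happens before step $k_*$ is at most
\[
C\sum_{b=2^jd,\ j\ge0}b^2\,\pr[2R+2\rho\ge b].
\]
Since $\E R^2<\infty$, this is below $1/4$ for large $d$. By the central limit theorem and $\E\nu<\infty$, step $k_*$ occurs before time $Cr^2$ with probability at least $3/4$. Thus, with probability at least $1/2$, the true process reaches by time $Cr^2$ a configuration of $n$ particles, two of which are within distance $d$.

For every finite configuration, up to translation, fix a sequence of transitions leading to at most one particle. For configurations of diameter at most $b$, these sequences stay within some distance $\phi(b)$ of their starting set. Begin with the group formed by the close pair. As long as another particle is within distance $\phi(b)+2\rho$ of the group, where $b$ is its current diameter, add that particle to it. After at most $n$ steps we have an isolated group of bounded diameter. With probability at least $c$, it follows its chosen sequence during the next unit of time while the other particles do nothing. The claim follows.

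By \eqref{front}, we may also require the diameter to stay below $Cr$, at the price of halving the probability. Induction on $n$ now gives $\pr[\tau\le C_nr^2]\ge c_n>0$ whenever $|\eta_0|\le n$.

For general $\eta_0$, \eqref{front} and \eqref{tight} give a constant $N$ such that, with probability at least $1/2$, at a uniform time in $[0,r^2]$ there are at most $N$ particles and the diameter is at most $Nr$. So $\pr[\tau\le Cr^2]\ge c$, with constants depending only on the system. Make $k$ successive attempts, using \eqref{front} to bound the diameter after each failure except on an event of probability $k^{-2}$. This gives $\pr[\tau>A_kr^2]\le(1-c)^k+1/k$ for some $A_k$.
\end{proof}

\begin{lemma}\label{finite}
Let $z_1<\dots<z_n$. Suppose that $\eta_0=\eta_0^L$ is finite, that $L^{-1}\eta_0^L$ lies within distance $o(1)$ of $\{z_1,\dots,z_n\}$, and that the parity of the group of particles near each $z_i$ does not depend on $L$. If $t_L\to t>0$, then $L^{-1}\be_{t_LL^2}$ converges in law, in the Hausdorff metric, to the state at time $t$ of ABM's of variance $D$ started from the $z_i$ of odd parity.
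\end{lemma}

\begin{proof}
Let the groups evolve independently. By Lemma \ref{collapse} and \eqref{front}, each is reduced to at most one particle in time $o(L^2)$, while moving by $o(L)$. By \eqref{donsker}, the odd groups then converge to independent Brownian motions.

Fix a small $\epsilon$ and stop when two groups first come within distance $\epsilon L$. The following events have probability tending to one as $L\to\infty$ and then $\epsilon\to0$. The union of the two groups is an even set of diameter at most $2\epsilon L$. All other distances between groups exceed $\epsilon^{1/2}L$, because independent Brownian motions have no triple or simultaneous collisions. By Lemma \ref{collapse} and \eqref{front}, the union dies within time $\epsilon^{3/2}L^2$, and meanwhile neither it nor any other group moves by more than $\epsilon^{2/3}L$. The corresponding Brownian pair collides within the same rescaled time.

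The remaining groups are therefore undisturbed, and we repeat the argument with them. There are at most $n/2$ repetitions, and almost surely $t$ is not a collision time.
\end{proof}

\subsection{Diffusive locality}

Hypothesis (H1) controls the invasion of the vacuum. To treat infinite systems we need to control the spread of influence through occupied regions as well.

\begin{lemma}\label{local}
Let $\eta_0$ and $\eta_0'$ agree on $(0,\infty)$, and let $L\ge1$. With probability at least $1-Ce^{-ca}$, the sets $\be_t$ and $\be'_t$ agree on $(aL,\infty)$ for all $t\le L^2$. The mirror statement also holds.
\end{lemma}

\begin{proof}
It is enough to treat finite configurations. Let $F(L)$ be the infimum of the numbers $F\geq 0$ such that, for all pairs, the rightmost disagreement advances by more than $F$ before time $L^2$ with probability at most $1/4$. The function $F$ is nondecreasing. It is finite because a ring advances the disagreement by at most $2\rho$. By the strong Markov property, an advance of more than $k(F(L)+2\rho+1)$ has probability at most $4^{-k}$. So we need $F(L)\le CL$, which follows if we show that
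\begin{equation}\label{rec}
F(4L)\le2F(L)+CL\qquad\text{for large }L.
\end{equation}

Let $W$ be the interval of length $\Lambda L$ with left end $2(F(L)+2\rho+1)+1$, where $\Lambda$ is an integer to be chosen. With probability at least $15/16$, all disagreements stay to the left of $W$ until time $L^2$. By (H2) there is a deterministic $t_0\le L^2$ such that $|\be_{t_0}\cap W|\le N:=16C_0\Lambda$ with probability at least $15/16$.

Put $b=1/(128C_0)$, and divide $[t_0,t_0+16L^2]$ into $m$ equal steps. Choose $m$ so large that, by \eqref{corridor}, an empty interval of length $bL$ keeps its middle third empty during a step with probability at least $1-1/(64m)$. Then choose $\Lambda>4mb$, so that $(2N+2m)b<\Lambda$.

Say that a set is $(n,\epsilon)$-sparse if it is covered by $n$ intervals of length $\epsilon L$. Put $\epsilon_m=b/2$ and choose $\epsilon_{m-1}\ge\dots\ge\epsilon_0>0$, all at most $b/2$, with the following property. For large $L$ and $n\le N$, an $(n,\epsilon_j)$-sparse configuration of diameter at most $\Lambda L$ is $(n,\epsilon_{j+1})$-sparse one step later, with probability at least $1-1/(16m)$. This is possible. Otherwise there would be counterexamples with $\epsilon_j\to0$ and $L\to\infty$. A subsequence of them would contradict Lemma \ref{finite}, since the number of ABM's does not increase.

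We construct intervals $W=W_0\supset W_1\supset\cdots$ and numbers $N=N_0\ge N_1\ge\cdots$ such that after $j$ steps:
\begin{itemize}
\item all disagreements lie to the left of $W_j$;
\item $\be\cap W_j$ is $(N_j,\epsilon_j)$-sparse;
\item $|W_j|\ge\big(\Lambda-(2(N-N_j)+j)b\big)L$.
\end{itemize}
From each end of $W_j$, lay consecutive blocks of length $bL$ until an empty block is found. A covering interval meets at most two adjacent blocks, and for $j<m$ we have $|W_j|>(2N_j+2)bL$. So two disjoint empty blocks are found. Suppose $k$ occupied blocks were passed. Then at least $k/2$ covering intervals were used up, and the particles between the two empty blocks form an $(N_{j+1},\epsilon_j)$-sparse set with $N_{j+1}=N_j-\lceil k/2\rceil$. Let $W_{j+1}$ be the interval between the midpoints of the two empty blocks. It is shorter than $W_j$ by $(k+1)bL$.

With conditional probability at least $1-1/(16m)$, the middle thirds of both blocks stay empty in both processes during the step. Then no disagreement enters $W_{j+1}$, and the particles in $W_{j+1}$ evolve as an isolated system. They end the step $(N_{j+1},\epsilon_{j+1})$-sparse, except on a further event of probability $1/(16m)$.

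The total probability of failure is at most $1/4$. Otherwise no disagreement passes the right end of $W$ before time $16L^2$. This proves \eqref{rec}.
\end{proof}

\subsection{Identification of the limit}

Put $L=\sqrt t$, and fix a large $A$ and a small $\delta$. By Lemma \ref{local}, applied on each side in turn, replacing $\eta_0$ by $\eta_0\cap[-AL,AL]$ changes $\be_t\cap[-AL/2,AL/2]$ with probability at most $Ce^{-cA}$. Make this replacement. Let $I=(-A,A)$ in the bulk case and $I=(-A,0)$ in the edge case.

Let $t_0$ be an independent uniform time in $[\delta L^2,2\delta L^2]$. By \eqref{front} and \eqref{tight}, the number of particles at time $t_0$ and their rescaled positions are tight. Pass to a subsequence along which they converge in law, jointly with $t_0/L^2\to\delta'$. Let $Z$ be the set of limiting positions of odd multiplicity. By Lemma \ref{finite}, $L^{-1}\be_t$ converges to ABM's of variance $D$ run from $Z$ for time $1-\delta'$.

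To identify $s_Z$, condition on $t_0$ and put $\sigma(x)=(-1)^{|\be_{t_0}\cap(x,\infty)|}$ and $b=\lceil\delta^{1/4}L\rceil$. Let $\sigma^x$ be the same spin for the process started from $\eta_0\cap[x-b,x+b]$, except that $\sigma^x=0$ if that process leaves $[x-2b,x+2b]$ before time $t_0$.

Remove first the initial particles to the left of $x-b$, and then those to the right of $x+b$. By Lemma \ref{local}, with high probability the first operation does not change $\be_{t_0}$ to the right of $x$, and the second does not change it on $(-\infty,x]$. As the total parity is conserved,
\[
\sigma(x)=\sigma^x\,(-1)^{|\eta_0\cap(x+b,\infty)|}
\]
except with probability $O(e^{-c\delta^{-1/4}})$.

Let $x,y$ be integers in $LI$, at distance more than $b$ from its ends, with $y-x>5b$. The variables $\sigma^x$, $\sigma^y(-1)^{|\eta_0\cap[y-b,y+b]|}$ and $\eta_0\cap(x+b,y-b)$ depend on disjoint sets of clocks and initial sites. The laws of the first two do not depend on $x,y$. Therefore
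\[
\E\,\sigma(x)\sigma(y)=c_L(1-2\theta)^{y-x-2b-1}+O(e^{-c\delta^{-1/4}}),\qquad|c_L|\le1.
\]
The main term tends to zero if $\theta<1$ and alternates in sign if $\theta=1$. In both cases, for $\varphi\in C_c^1(I)$ and small $\delta$,
\[
\E\Big(\int\varphi\, s_Z\Big)^2\le C_\varphi\,\delta^{1/4}.
\]
In the edge case \eqref{front} also shows that $s_Z=1$ on $(\delta^{1/4},\infty)$ with probability $1-O(e^{-c\delta^{-1/4}})$. These bounds do not depend on the subsequence. So, as $\delta\to0$ and then $A\to\infty$, $s_Z$ converges in probability to $0$, respectively $\one_{(0,\infty)}$, in the weak-$*$ topology of $L^\infty(\R)$.

If $g_u$ is the $N(0,u)$ density, then
\[
\K^s_u(x,y)=\erfc\Big(\frac{y-x}{\sqrt{4u}}\Big)+\iint_{x'<y'}\big(g_u(x-x')g_u(y-y')-g_u(x-y')g_u(y-x')\big)s(x')s(y')\,dx'dy'.
\]
So, for $u$ bounded away from zero, the kernel of Theorem \ref{known} is bounded and pointwise continuous in $u$ and, weak-$*$, in $s$. The probability that a bounded set is empty is the inclusion--exclusion series in the intensities. Hadamard's inequality dominates this series, so it is continuous as well. Division by $\sqrt{2D}$ turns variance $D$ at time $1$ into variance $1$ at time $1/2$. Theorem \ref{known} now gives the first assertion.

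For the half-line initial condition, \eqref{front} shows that $\pr[\max\be_t>a\sqrt t]\le Ce^{-ca}$. Taking $J=[x,a]$ and letting $a\to\infty$ gives \eqref{edge}. Theorem \ref{main} is proved.

\section{The proof of Theorem \ref{weak}}\label{sec3}

Hypothesis (H0) is clear. By (B2), neighbouring particles can be brought within distance $\rho_0$, and then (B3) applies.

The proof of (H1) and (H2) uses constants $\gamma\in(0,1)$, $B$, $\kappa_0$ and $M$, chosen in this order in terms of $\alpha_0$ and $\rho$. Constants $c,C$, and those implied by $\lesssim$ and $\asymp$, may depend on all of these but on nothing else. We then choose $K\ge1$, then $\delta$, and finally $\varepsilon$. A quantity is \emph{small} if it can be made as small as we wish by the choice of $\delta$ and $\varepsilon$. Put
\[
p=2+\gamma/2,\qquad p_1=2+\gamma,\qquad\beta=2/p<1,\qquad A=\delta^{1/2-p},\qquad d_0=\delta^{-1/\beta}.
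\]

\subsection{Correctors and clouds}

For an odd set $S=\{x_1<\dots<x_n\}$ let $X(S)=x_1-x_2+\dots+x_n$. This point lies in the hull of $S$, and one transition moves it by at most $2\rho$. Primes denote values after a transition, and $\langle\,\cdot\,\rangle$ is the sum over transitions weighted by their rates, so that $\G F=\langle F'-F\rangle$. By strict concavity there is $c_1>0$ such that, with $\varsigma=p/p_1$,
\begin{equation}\label{concave}
z^\varsigma-1\le\varsigma(z-1)-c_1\frac{(z^\varsigma-1)^2}{1+z^\varsigma},\qquad z\ge0.
\end{equation}

Let $\ell\in\{0,1,\dots,\infty\}$. An \emph{$\ell$-corrector} consists of a number $v$ and translation invariant functions $\chi,Z$ on finite odd sets. With $m=X+\chi$, $q=\langle(m'-m)^2\rangle$ and $Q(S)=|S|+q(S)$, they must satisfy
\begin{itemize}
\item[(C1)] $|\chi|\le Kr$ and $r^p\le Z\le Kr^p$ on all odd sets;
\item[(C2)] $\G m=v$ on sets with $r\le\ell$;
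\item[(C3)] $\G Z+c_1\big\langle(Z'-Z)^2/(Z+Z')\big\rangle\le-Q$ on sets with $0<r\le\ell$.
\end{itemize}
Evaluating at a single particle gives $|v|\lesssim K\varepsilon$ and $q=\mu_2+O(K^2\varepsilon)$ there, where $\mu_2=\sum z^2\mu(z)$.

Given an $\ell$-corrector and a scale $L\ge2\rho$ with $\delta L^\beta<\ell+1$, we maintain a partition of the finite set $\eta_t$ into odd \emph{clouds} $S_1,\dots,S_n$ with positions $y_i=m(S_i)$, $y_1<\dots<y_n$. Let $g_i^\pm$ be the gaps from $y_i$ to the adjacent positions, infinite if there are none. Put $d_i=\min(g_i^-,g_i^+,L)$. We require that
\begin{equation}\label{adm}
r(S_i)\le\delta d_i^\beta\qquad\text{for all }i.
\end{equation}
In particular $r(S_i)\le\ell$. Call $S_i$ \emph{free} if $d_i\ge d_0$ and \emph{crowded} otherwise. A crowded cloud is a single particle, and we call it \emph{touching} if another particle lies within distance $\rho_0$. A cloud is \emph{composite} if it has more than one particle. For a free cloud, before and after any one of its transitions,
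\begin{equation}\label{size}
r(S_i)\lesssim\delta d_i^\beta,\qquad AZ(S_i)\lesssim K\delta^{1/2}d_i^2,
\end{equation}
and its particles and its position lie within $CK\delta d_i^\beta\le d_i/100$ of $y_i$. So a free cloud does not interact with any other.

Initially every particle is a cloud. A transition in a free cloud updates that cloud. The particles produced by a transition of a crowded cloud become clouds of their own. After each transition, any cloud violating \eqref{adm} is \emph{released}, that is, split into single particles. This is repeated until \eqref{adm} holds. In the course of it a gap adjacent to a composite cloud shrinks by at most a tenth, so \eqref{size} stays valid. The partition is only bookkeeping and does not alter $\eta_t$.

Let $\omega>0$ satisfy $|\omega'|\le\kappa\omega$ and $|\omega''|\le\kappa^2\omega$, where $\kappa=\kappa_0/L$ and the primes are derivatives. Write $\omega_i=\omega(y_i-vt)$, $Z_i=Z(S_i)$ and so on. Define
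\[
\varphi(g)=\int_0^g(1+u^{\beta-1})e^{-u/L}du,\qquad\lambda(g)=g^{\beta-2}+\frac1L,\qquad w(g)=\lambda(g)e^{-g/L}+\frac1L,
\]
\begin{equation}\label{psi}
\Psi_t=\sum_i\omega_i\Big(B+\sum_\pm\big[\varphi(g_i^\pm)+AZ_i\,w(g_i^\pm)\big]\Big).
\end{equation}
By \eqref{size}, $\Psi\asymp\sum_i\sum_\pm\omega_i\min(g_i^\pm,L)$. The main estimate is the following lemma, proved in the Appendix. Its mechanism is that the concavity of $\varphi$ pays for the creation of composite clouds, while the terms $AZ_iw$ pay for their release.

\begin{lemma}\label{lyap}
Let $A_i=A$ if $S_i$ is composite and $A_i=1$ otherwise. Then
\[
\Psi_t+c\int_0^t\sum_i\omega_i\lambda(d_i)A_iQ_i\,ds+\delta^{-1/4}\sum_{\text{releases in }[0,t]}\omega_i\,r(S_i)-\frac CL\int_0^t\sum_{i:\,d_i=L}\omega_i\,ds
\]
is a local supermartingale.
\end{lemma}

\subsection{One step of the induction}

Suppose that an $\ell$-corrector is given, $\ell<\infty$, and that $\eta_0$ is odd with $0<r=r(\eta_0)\le\ell+1$. Run the clouds at scale $L=2Mr$, where $M\geq2\rho$. Stop at the first time $\tau_1$ at which $n=1$ or $r(\eta_t)>\min(Mr,\ell+1)$. We call this a \emph{stage}.

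\begin{lemma}\label{stage}
We have
\begin{equation}\label{st1}
\E\int_0^{\tau_1}|\eta_t|\,dt\lesssim r^2,\qquad\E\tau_1^2\lesssim r^4,\qquad\E\big(X(\eta_{\tau_1})-X(\eta_0)-v\tau_1\big)^2\lesssim r^2,
\end{equation}
\begin{equation}\label{st2}
\E\big[r(\eta_{\tau_1})^{p_1};\,r(\eta_{\tau_1})\le\ell+1\big]\le\tfrac12r^{p_1}.
\end{equation}
\end{lemma}

\begin{proof}
Use Lemma \ref{lyap} with $\omega=1$. Before $\tau_1$ we have $n\geq3$, all $d_i<L$, and $\Psi\lesssim L$. Let $n_c$ and $n_t$ be the numbers of crowded and touching clouds. Then, with integrals and sums running up to $\tau_1$,
\begin{equation}\label{apriori}
\begin{gathered}
\E\int\sum_iQ_i\lesssim L^2,\qquad\E\int\sum_{\text{composite}}Q_i\lesssim\frac{L^2}A,\qquad\E\sum_{\text{releases}}r(S_i)\lesssim\delta^{1/4}L,\\
\E\int n_c\lesssim d_0^2L,\qquad\E\int n_t\lesssim L.
\end{gathered}
\end{equation}
The same bounds hold conditionally from any earlier stopping time. We use the energy inequality \cite[Chapter VI]{DM}: if the jumps and the conditional expected future increments of an adapted increasing process are bounded by $b$, then its total increase has second moment $\lesssim b^2$. This and \eqref{apriori} give the first two bounds in \eqref{st1}.

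For the third, put $Y=\sum_i(-1)^{i+1}y_i$. Every cloud is odd, so $X(\eta)=\sum_i(-1)^{i+1}X(S_i)$, and hence $|Y-X(\eta)|\lesssim K\delta L\le L$. By (C2) and (B2), $Y_t-vt$ is the sum of two terms. The first is a martingale with bracket $\lesssim\int\sum_iQ_i$. The second comes from the transitions of touching particles, the $\alpha_1$-transitions of crowded ones, the drift $v$ of crowded ones, and the releases. By \eqref{apriori}, its variation has conditional expectation $\lesssim L(1+K\varepsilon d_0^2+K\delta^{1/4})\lesssim L$, and its jumps are $\lesssim L$. The energy inequality completes the proof of \eqref{st1}.

To prove \eqref{st2}, let $g_j=y_{j+1}-y_j$ and put
\[
f=\sum_{j<k,\ j\text{ odd},\ k\text{ even}}g_jg_k,\qquad H=y_n-y_1+C_2n,\qquad V=H^2+6f,
\]
where $C_2$ is a large constant. For $n\ge3$ we have $V\asymp H^2\asymp(y_n-y_1)^2$. The function $f$ is the area of the set of pairs $x<x'$ such that an odd number of positions lie to the left of $x$ and an even number to the left of $x'$. So a transition of a crowded particle changes $f$ by $O(H)$.

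Consider first the ideal case in which all clouds are single particles and only $\alpha_0$ acts. To each transition we attach an upper bound $W$ for $V'-V$, with $|W|\lesssim H$.
\begin{itemize}
\item For a touching particle, $H'\le H+2\rho$ by (B1), and $H'\le H-C_2$ if the number of particles decreases. So we may take $W=C_3H$ in general and $W=(C_3-C_2)H$ in the latter case, with $C_3$ independent of $C_2$. By (B3), for large $C_2$ this particle contributes at most $-6\mu_2$ to $\langle W\rangle$.
\item For any other particle take $W=V'-V$. As a function of $y_i$, $V$ is a quadratic with leading coefficient $\one_{\{i\in\{1,n\}\}}-6\cdot\one_{\{i\text{ even}\}}$. The particle contributes $\mu_2$ times this coefficient.
\end{itemize}
Hence $\langle W\rangle\le\mu_2(2-3(n-1))\le-\mu_2n$, while $\langle W^2\rangle\lesssim nV$. For $x\ge-1$ we have $(1+x)^{1+\gamma}\le1+(1+\gamma)x+\gamma x^2$. So the drift of $V^{1+\gamma}$ is at most
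\begin{equation}\label{vdrift}
(1+\gamma)V^\gamma\langle W\rangle+\gamma V^{\gamma-1}\langle W^2\rangle.
\end{equation}
We fix $\gamma$ so small that this is negative in the ideal case. The choice depends only on $\alpha_0$ and $\rho$.

Now return to the true dynamics. Since $\sum_i\partial_{y_i}V=0$, we may subtract $v\,\partial_{y_i}V$ from the contribution of each cloud to $\langle W\rangle$. By (C2), a free cloud then contributes $q_i$ times the coefficient above to $\langle W\rangle$, and $O(q_iV)$ to $\langle W^2\rangle$. For a crowded cloud, $\alpha_1$ and $v$ add $O(K\varepsilon H)$ to $\langle W\rangle$ and $O(\varepsilon V)$ to $\langle W^2\rangle$. Comparing with the ideal case, \eqref{vdrift} is
\[
\lesssim L^{2\gamma}\Big(\sum_{\text{composite}}Q_i+K^2\varepsilon n+K\varepsilon Ln_c\Big).
\]
A release increases $V^{1+\gamma}$ by $O(KL^{1+2\gamma}r(S_i))$. By \eqref{apriori}, $\E V_{\tau_1}^{1+\gamma}$ therefore exceeds $V_0^{1+\gamma}$ by at most a small multiple of $L^{2+2\gamma}$.

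If $n=1$ at time $\tau_1$, then $r(\eta_{\tau_1})\le2\delta Mr$ by \eqref{adm}. If $r(\eta_{\tau_1})>Mr$, then $V_{\tau_1}\ge(Mr/2)^2$. Consequently
\[
\pr[r(\eta_{\tau_1})>Mr]\le C_4M^{-2-2\gamma}+\text{small},
\]
with $C_4$ independent of $M$. Always $r(\eta_{\tau_1})\le2Mr$, and $p_1<2+2\gamma$. Choosing $M$ large gives \eqref{st2}.
\end{proof}

\subsection{Existence of correctors}

\begin{lemma}\label{exist}
For suitable $K$, $\delta$ and $\varepsilon$ there is an $\infty$-corrector.
\end{lemma}

\begin{proof}
A $0$-corrector is given by $\chi=0$, $Z=r^p$ and $v=\G X(\{0\})$. Suppose $(v,\chi,Z)$ is an $\ell$-corrector. Let $\tau$ be the first time $t\geq0$ at which $|\eta_t|=1$ or $r(\eta_t)>\ell+1$. Up to time $\tau$ the process is a finite Markov chain modulo translations.

Start from an odd set $S$ of diameter $r$, and divide $[0,\tau]$ into successive stages, each starting with every particle as a cloud. Let $r_k$ be the diameter after $k$ stages, with $r_k=0$ if $\tau$ has been reached. By \eqref{st2}, $\E r_k^{p_1}\le2^{-k}r^{p_1}$. Summing \eqref{st1} over the stages gives
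\begin{equation}\label{sum}
|\tilde\chi(S)|\lesssim r,\qquad\vartheta(S)\lesssim r^2,\qquad\E_S\sup_{t\le\tau}r(\eta_t)^{p_1}\lesssim r^{p_1},
\end{equation}
where $\tilde\chi(S)=\E_S[X(\eta_\tau)-X(S)-v\tau]$ and $\vartheta(S)=\E_S\tau$.

On sets with $0<r\le\ell+1$ we have $\G(X+\tilde\chi)=v$ and $\G\vartheta=-1$. Put $\hat\chi=\tilde\chi-(\hat v-v)\vartheta$. Then $\G(X+\hat\chi)=\hat v$ on those sets. The same holds on single particles if we define $\hat v$ by
\[
(\hat v-v)\big(1+\G\vartheta(\{0\})\big)=\G(\tilde\chi-\chi)(\{0\}).
\]
Here $\G\vartheta(\{0\})\ge0$. The function $\tilde\chi-\chi$ is harmonic on sets with $0<r\le\ell$, vanishes on single particles, and is $O(Kr)$. By optional stopping and the last bound in \eqref{sum}, it is $O(K(\ell+1)^{1-p_1})$ on sets of diameter at most $2\rho$. Hence
\[
|\hat v-v|\lesssim K\varepsilon(\ell+1)^{1-p_1},\qquad\text{so that}\qquad|\hat v-v|\le\frac1{\ell+1}\quad\text{and}\quad|\hat\chi|\lesssim r.
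\]

Define $\hat m,\hat q,\hat Q$ from $\hat\chi$. The process $\hat m(\eta_t)-\hat vt$ is a martingale up to time $\tau$. Over one stage started at diameter $r\le\ell+1$, \eqref{st1} gives
\[
\E\int_0^{\tau_1}\hat q\,dt=\E\big(\hat m(\eta_{\tau_1})-\hat m(\eta_0)-\hat v\tau_1\big)^2\lesssim r^2+\frac{r^4}{(\ell+1)^2}\lesssim r^2.
\]
Summing over stages once more, the function
\[
U(S)=\E_S\Big[\sup_{t\le\tau}r(\eta_t)^{p_1}+\int_0^\tau\hat Q(\eta_t)\,r(\eta_t)^{p_1-2}dt\Big]
\]
satisfies $r^{p_1}\le U\lesssim r^{p_1}$. Conditioning on the first transition shows that $\G U\le-\hat Qr^{p_1-2}$ when $0<r\le\ell+1$. By \eqref{concave}, $\hat Z=CU^{p/p_1}$ satisfies (C3) for a large enough $C$.

The resulting bounds $|\hat\chi|\lesssim r$ and $r^p\le\hat Z\lesssim r^p$ have constants independent of $K$ and $\ell$. We take $K$ to be the larger of these constants. Then $(\hat v,\hat\chi,\hat Z)$ is an $(\ell+1)$-corrector, and by induction $\ell$-correctors exist for all $\ell$. By (C1), a subsequence converges pointwise. Conditions (C2) and (C3) involve finite sums and pass to the limit.
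\end{proof}

\subsection{Verification of (H1) and (H2)}

Use the $\infty$-corrector with $L=\sqrt T$. It suffices to consider $L\ge2\rho$. Every particle lies within distance $L$ of the position of its cloud.

For (H2) take $\omega(y)=1/\cosh\kappa(y-y_*)$ with $y_*\in I$. Then $\Psi\lesssim L$ at all times, and the last integral in Lemma \ref{lyap} contributes $O(L)$ up to time $L^2$. Since $\lambda\ge1/L$ and $Q_i\ge|S_i|$, we get $\E\int_0^T\sum_i\omega_i|S_i|\,dt\lesssim L^2$, which implies (H2).

For (H1), assume $\max\eta_0=0$ and take $\omega(y)=e^{\kappa y}$. The last term in Lemma \ref{lyap} has rate $\lesssim\Psi/L^2$, so $e^{-Ct/L^2}\Psi_t$ is a nonnegative supermartingale. Moreover $\Psi_0\lesssim L$, and $\Psi_t\gtrsim Le^{\kappa(y_n-vt)}$ while $\eta_t\neq\emptyset$. The maximal inequality gives
\[
\pr\Big[\sup_{t\le T}\max\be_t>aL\Big]\lesssim e^{-\kappa_0a}.
\]
The left end is treated with $\omega(y)=e^{-\kappa y}$. Theorem \ref{weak} is proved.

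\section{The proof of Theorem \ref{strong}}\label{sec4}

Nearest neighbour jumps have positive rates, which gives (H0). Let $v=-\sum z\mu(z)$, and let $\mathcal S$ be the random walk from $0$ with jump rates $\mu$.

For (H2), let $I'$ be the $C\sqrt T$-neighbourhood of $I+vT$, and put $\varphi_t(x)=\pr[x-\mathcal S_{T-t}\in I']$. For large $C$, Chebyshev's inequality gives $\varphi_t\ge1/2$ on $I+vt$. By the hypothesis on $\G\sigma_x$, the process $\sum_x\varphi_t(x)\sigma_x(t)$ is a martingale on $[0,T]$, and it is bounded by $C\sqrt T$. A particle at $x$ jumps to the right at rate at least $c$, which flips only $\sigma_x$. So the bracket of the martingale grows at rate at least $c\sum_{x\in\eta_t}\varphi_t(x)^2$. This proves (H2).

For (H1), assume $\max\eta_0=0$. Put $e_x=(1-\sigma_x)/2$, which is $0$ for $x\ge\max\eta$ and $1$ at $x=\max\eta-1$. Let $\psi_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1/2,\infty)$. Take a large constant $\Lambda$, a much larger constant $b_0$, and $b\ge4b_0$. Define
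\[
\psi(x)=\frac{\Lambda\,\psi_0(x/b)}{b-x},\qquad N_t=\sum_x\psi(x-vt)\,e_x(t),
\]
so that $N_0=0$. Stop when $y=\max\be_t$ first reaches $b-b_0$.

Sum by parts and expand $\psi$. The first order terms cancel by the choice of $v$, so the drift of $N$ is at most $C\Lambda(b-y\vee0)^{-2}$, with $C$ independent of $\Lambda$. By concavity, the drift of $1-e^{-N}$ is at most $e^{-N}$ times the drift of $N$. If $y\ge b/2$, the jump of the rightmost particle to the right lowers this bound by $ce^{-N}\Lambda^2(b-y)^{-2}$. So for large $\Lambda$ the drift of $1-e^{-N}$ is always at most $C\Lambda/b^2$.

At the stopping time, $N\ge\Lambda/(b_0+1)$. Hence $\pr[\sup_{t\le T}\max\be_t\ge b]\le C'T/b^2$. Integrating over $b$ gives (H1) for the right end. The left end is symmetric. Theorem \ref{strong} is proved.

\appendix
\section{The proof of technical lemmas}\label{app}

\subsection{Lemma \ref{stable}}

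Modulo translations, the process on finite odd sets is a countable Markov chain. We must show that the one-particle state is positive recurrent. Start from $\{0\}$ and let $U$ be uniform on $[0,T]$. Let $J_k$ be the set of configurations in which some particle has no other within distance $k$.

We first show that $\limsup_{T\to\infty}\pr[\eta_U\in J_k]\ge c_0$, with $c_0>0$ independent of $k$. By \eqref{tight}, along some sequence $T\to\infty$ the number of particles and the list of gaps of $\eta_U$ converge in law, if gaps are allowed to be infinite. Choose $N$ and $k_0$ such that, in the limit, with probability above $1/2$ there are at most $N$ particles and all finite gaps are at most $k_0$.

Then for every $k$ and all large $T$ in the sequence, with probability at least $1/2$ the set $\eta_U$ has at most $N$ particles and splits into groups of diameter at most $Nk_0$, separated by more than $2k$. One of the groups is odd. By (H0), with probability at least $c(N,k_0)$ it is reduced to a single particle during the next unit of time, moving a bounded distance, while all other particles do nothing. For large $k$ this gives $\eta_{U+1}\in J_k$. The total variation distance between the laws of $U$ and $U+1$ tends to zero, and the bound follows.

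Now suppose that the one-particle state is not positive recurrent. Then the expected time spent in it during $[0,u]$ is $o(u)$ as $u\to\infty$. By the strong Markov property this is uniform in the starting state. Choose $N'$ with $\pr[|\eta_U|>N']\le c_0/2$ for all $T\geq1$. On the complementary event, split $\eta_U$ into groups at the gaps larger than $u^2$. By \eqref{front}, with probability $1-o(1)$ as $u\to\infty$, the groups evolve independently for time $u$ and each moves by less than $u^2/4$.

If $k>2N'u^2$, the configuration can then belong to $J_k$ only when some group consists of one particle. So for $U'$ uniform on $[0,u]$,
\[
\pr[\eta_{U+U'}\in J_k]\le c_0/2+o(1)\qquad(u\to\infty),
\]
uniformly in $T$. Fix a large $u$ and let $T\to\infty$. The total variation distance between the laws of $U$ and $U+U'$ tends to zero, so this contradicts the first part.

\subsection{Lemma \ref{regen}}

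Observe the $n$ copies modulo translations at integer times. By Lemma \ref{stable}, the probability that they are all single particles has a positive limit. So this state is positive recurrent, and $\E\nu<\infty$.

Let $b\ge\max(a,\rho)$. Apply \eqref{front}, with $T=b^2/a^2$, at the first time that some particle is farther than $b$ from the starting point of its copy. This gives
\[
\pr[R>3b]\le\pr[\nu>b^2/a^2]+nCe^{-ca}\,\pr[R>b].
\]
Choose $a$ with $9nCe^{-ca}\le1/2$. Multiply by $b$, integrate up to a finite limit, and absorb the last term into the left hand side. This bounds $\E R^2$ by a constant times $1+\E\nu$.

\subsection{Lemma \ref{lyap}}

We take $B$ large and then $\kappa_0$ small, with $B\kappa_0\le1$. In this subsection, primes on $\varphi,w,\omega,F,h$ denote derivatives, and $\hat g=\min(g,L)$. For $g\ge1$ and $a,u>0$,
\begin{equation}\label{facts}
\begin{gathered}
-\varphi''(g)\ge\max\big((1-\beta)\lambda(g)e^{-g/L},\ \varphi'(g)/L\big),\qquad\varphi'(a+u)\le e^{-a/L}\varphi'(u),\\
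|w'(g)|\lesssim\lambda(g)e^{-g/L}/\hat g,\qquad|w''(g)|\lesssim\lambda(g)e^{-g/L}/\hat g^2.
\end{gathered}
\end{equation}
Also $w$ is decreasing, $\varphi(\infty)\lesssim L$, $\omega(y+u)\le e^{\kappa|u|}\omega(y)$, and $w(g_i^-)+w(g_i^+)\asymp\lambda(d_i)$.

\smallskip
\emph{Deletion of a position.} Suppose that $y_i$, with gaps $a$ on the left and $b$ on the right, is deleted. The $\varphi$-term of its left neighbour increases by
\[
\omega_{i-1}\big(\varphi(a+b)-\varphi(a)\big)\le\omega_ie^{\kappa a}e^{-a/L}\varphi(b)\le\omega_i\varphi(b).
\]
Likewise, that of its right neighbour increases by at most $\omega_i\varphi(a)$. Their $w$-terms decrease. So $\Psi$ decreases by at least $B\omega_i$.

\smallskip
\emph{Insertion of a particle.} Suppose that a single particle is inserted at $z$, at distance $u\lesssim L$ from the nearest position $y$, which carries no $Z$-term. We omit the shift by $vt$. The $\varphi$-terms increase by at most
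\[
(\omega(y)+\omega(z))\varphi(u)+|\omega(z)-\omega(y)|\varphi(\infty)\lesssim(1+u)\,\omega(y).
\]
If the cloud $S_j$ on the other side of $z$ is composite and at distance $g$ from $y$, its $w$-term increases by $\lesssim\omega_jAZ_j\,u\,\lambda(g)e^{-g/L}/\hat g\lesssim u\,\omega(y)$, by \eqref{size} and \eqref{facts}. So $\Psi$ increases by at most $B\omega(z)+C(1+u)\omega(y)$, with $C$ independent of $B$.

\smallskip
\emph{Releases.} Let $S_i$ have diameter $r>\delta d_i^\beta$. First remove its $Z$-term. Since $\beta p=2$, this lowers $\Psi$ by at least
\[
c\,\omega_iAr^pd_i^{\beta-2}\ge c\,\omega_iA\delta^{p-1}r=c\,\delta^{-1/2}\omega_ir.
\]
Then insert the particles of $S_i$ one by one, working outwards from $y_i$, and finally delete $y_i$. This costs $O(Kr\omega_i)$. In total, $\Psi$ decreases by at least $\delta^{-1/4}\omega_ir$.

\smallskip
It remains to bound the drift of $\Psi$ before releases. The function $\Psi$ depends on time only through the variables $y_i-vt$. So we assign to the cloud $S_i$ its own transitions and the term $-v\,\partial_{y_i}\Psi$. We show that it contributes at most
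\begin{equation}\label{goal}
-c\,\omega_i\lambda(d_i)A_iQ_i+CL^{-1}\omega_i\one_{\{d_i=L\}}.
\end{equation}

For a crowded cloud, $|\partial_{y_i}\Psi|\lesssim\omega_i$ by \eqref{size} and \eqref{facts}, and each transition increases $\Psi$ by $O(\omega_i)$. So $\alpha_1$ and $v$ contribute $O(K\varepsilon\omega_i)$. This is a small multiple of $\omega_i\lambda(d_i)\ge\omega_id_0^{-2}$, and we need only consider $\alpha_0$ for such clouds.

\smallskip
\emph{Touching particles.} Perform a transition by inserting the new particles and then deleting the removed ones. If it changes the number of particles by $k$, then $\Psi$ increases by at most $\omega_i(Bk+C+CB\kappa)$, with $C$ independent of $B$. By (B1) and (B3), the contribution is at most $(C-cB)\omega_i\le-\omega_i$ for large $B$. This gives \eqref{goal}.

\smallskip
\emph{All other clouds.} Their transitions preserve the order of the positions. With the other clouds fixed, write $\Psi=F(y_i)+AZ_i\,h(y_i)$, where $h=\omega\sum_\pm w(g^\pm_i)$.

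Up to a constant, $F$ consists of $\omega\cdot(B+\sum_\pm\varphi(g_i^\pm))$ and the terms $\omega_j(\varphi(g)+AZ_jw(g))$ of the neighbours. The neighbours' terms are concave in $g$, because $AZ_j|w''|$ is a small multiple of $-\varphi''$ by \eqref{size} and \eqref{facts}. By \eqref{facts} again, the first term has second derivative at most
\[
\omega\cdot\Big((1-2\kappa_0)\sum_\pm\varphi''(g_i^\pm)+\kappa^2\big(B+2\varphi(\infty)\big)\Big).
\]
For small $\kappa_0$ it follows that, throughout the range of one jump,
\[
F''\le\omega_i\big(-c\lambda(d_i)+CL^{-1}\one_{\{d_i=L\}}\big).
\]
The first order term vanishes, by (B2) for a crowded cloud and by (C2) for a free one. So $F$ contributes at most half this bound times $\mu_2$, respectively $q_i$.

For a single particle $Q_i\asymp q_i\asymp1$ and $Z_i=0$. If it is free, the term $AZh$ contributes $O(AK\varepsilon h)$, which is a small multiple of $h\asymp\omega_i\lambda(d_i)$. This proves \eqref{goal} for single particles.

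For a composite cloud, $|h'|\lesssim h/d_i$ and $|h''|\lesssim h/d_i^2$ over the range of one jump. Writing $\Delta$ for increments, the contribution of $Zh$ is
\[
h\,\G Z+Z\big(\langle\Delta h\rangle-vh'\big)+\langle\Delta Z\,\Delta h\rangle .
\]
Apply (C2) to the second term and the arithmetic--geometric mean inequality to the third. By \eqref{size}, $Z$ and $Z'$ are $O(K\delta^pd_i^2)$. The sum is therefore at most
\[
h\Big(\G Z+c_1\Big\langle\frac{(\Delta Z)^2}{Z+Z'}\Big\rangle+CK\delta^pq_i\Big)\le-\tfrac12hQ_i,
\]
by (C3). After multiplication by the large constant $A$, this absorbs the contribution of $F$, which is at most $Cq_i\omega_i\lambda(d_i)$. So \eqref{goal} holds in all cases, and Lemma \ref{lyap} is proved.

\end{document}
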